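\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\UHP}{\mathbb H}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title[Area of Siegel Julia sets]{The area of Julia sets of quadratic Siegel polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Julia set of $e^{2\pi i\theta}z+z^2$ has zero area for every Diophantine $\theta$, and for a large class of Liouville numbers as well. In the opposite direction, we construct a dense set of Herman numbers $\theta$ for which the Julia set has positive area. In particular, a quadratic Julia set can have positive area while the Siegel disk is bounded by a Jordan curve through the critical point. Both results come from an analysis, uniform in $\theta$, of how Lebesgue measure passes from one renormalization level to the next.
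\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We write the quadratic polynomial with a fixed point of multiplier $\lambda=e^{2\pi i\theta}$ as
\[
 f_\theta(z)=z^2+\lambda/2-\lambda^2/4 .
\]
It is conjugate to $\lambda z+z^2$ by a translation. The fixed point is $\alpha=\lambda/2$ and the critical orbit is $c_j=f_\theta^j(0)$. Let $J_\theta$ be the Julia set, $K_\theta$ the filled Julia set, and $\Delta_\theta$ the Siegel disk when it exists. For irrational $\theta=[0;a_1,a_2,\dots]$, let $p_n/q_n$ be the convergents.

How does the area of $J_\theta$ depend on the arithmetic of $\theta$? The area is zero when $\theta$ is of bounded type, by work of Petersen \cite{Pet} and McMullen \cite{McM}. Petersen and Zakeri \cite{PZ} extended this to the case $\log a_n=O(\sqrt n)$. Buff and Ch\'eritat \cite{BC12} found Cremer and Siegel parameters for which the area is positive. Their Siegel examples are produced by shrinking the Siegel disk away from the critical point. This led to the following question, recorded as open in \cite[Question 1.2]{QQ}: \emph{does the Julia set of a quadratic Siegel polynomial have positive area exactly when the critical point is off the boundary of the Siegel disk?}

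In this paper we enlarge the zero area class to include all Diophantine numbers, and we answer the question in the negative. The starting point is the uniform control of the external map and of the main bubble obtained by Dudko and Lim \cite{DLi} from the pseudo-Siegel bounds of Dudko and Lyubich \cite{DL22}.

\subsection{Diophantine numbers and Herman numbers}
Write $\log^{(k)}$ and $\exp^{(k)}$ for the $k$-fold iterates.

\begin{thmx}[Zero area]\label{thm:A}
Suppose there are $k\ge1$ and $A\ge 1$ such that
\begin{equation}\label{eq:class}
 \log^{(k)}q_{n+1}\le A\log^{(k)}q_n\qquad\text{for all large }n .
\end{equation}
Then $\area J_\theta=0$. In particular (the case $k=1$), this holds for every Diophantine $\theta$.
\end{thmx}

For comparison with \cite{PZ}, note that $\log a_n$ may grow exponentially for a Diophantine number.

An irrational $\theta$ is a \emph{Herman number} if every analytic circle diffeomorphism with rotation number $\theta$ is analytically linearizable. Diophantine numbers are Herman numbers \cite{Yoc}.

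\begin{thmx}[Positive area]\label{thm:B}
Let $\eta>0$, and let $\theta_*$ be a number of bounded type whose partial quotients are all at least $N\ge1$. There is a Herman number $\theta$, with all partial quotients at least $N$, such that
\[
 |\theta-\theta_*|<\eta\qquad\text{and}\qquad \area J_\theta>\area K_{\theta_*}-\eta .
\]
In particular, Herman numbers with $\area J_\theta>0$ are dense.
\end{thmx}

For Herman numbers the critical point lies on $\partial\Delta_\theta$ \cite{Her}. If $N$ is large, then $\partial\Delta_\theta$ is a Jordan curve \cite{SY}. We conclude:

\begin{corx}
There is a quadratic polynomial whose Julia set has positive area and whose Siegel disk is bounded by a Jordan curve through the critical point.
\end{corx}

\subsection{Outline of the argument}
In Section \ref{sec:disks} we construct, for every $\theta$ and every level $n$, a disk $V_n$ on which the first $2q_n$ iterates are close to rotations. A point of $V_n$ has a \emph{height} $y_n$, which is its conformal depth in units of $1/q_n$. Section \ref{sec:levels} compares consecutive levels. If $y_n\gg\log a_{n+1}$, the height is roughly multiplied by $q_{n+1}/q_n$. Otherwise a definite part of every unit cell, a \emph{finger}, has its height exponentiated. Another definite part, a \emph{fjord}, may drop out.

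The two theorems reflect the following distinction. Herman's condition says that a point which \emph{always} falls into fingers eventually reaches the Siegel disk. The area depends on \emph{how likely} this is.

Under \eqref{eq:class}, a bounded number of fingers suffice from height $\asymp\log n$ at level $n$. In Section \ref{sec:rings} we show that an orbit approaching the postcritical set must cross a ring at every level, and that each crossing is a new chance to be captured. The chance at level $n$ is at least $(\log n)^{-C}$, and Theorem \ref{thm:A} follows from the maximal inequality.

For Theorem \ref{thm:B} we perturb $\theta$ many times in a row. Each perturbation keeps the fingers needed for Herman's condition, while the fjords remove a definite fraction of the area that these fingers attract.

\subsection{Remarks and related work}
The perturbations in Section \ref{sec:positive} are those of Buff and Ch\'eritat \cite{BC12}, and the nested subdisks go back to \cite{ABC}. The fingers correspond to the lower bound on the density of perturbed Siegel disks in \cite{BC12}. Lemma \ref{lem:exits} is a version of the main area estimate of that paper, which builds on \cite{McM}; our proof does not need high type. The upper bound given by the fjords is what makes the construction compatible with Herman's condition. The disks $V_n$ play the role of the pseudo-Siegel disks of \cite{DL22}, and the passage between levels is a weak form of sector renormalization, for which see \cite{DLL}.

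Explicit arithmetic conditions for positive area are given in \cite{QQ}. The area of the postcritical set is studied in \cite{Che,Lim}, and infinitely renormalizable Julia sets of positive area are constructed in \cite{AL}. We do not obtain a necessary and sufficient condition for zero area, and we do not decide whether a Cremer Julia set can have zero area.

\subsection{Conventions}
Constants are \emph{universal}, that is, independent of $\theta$ and $n$, unless stated otherwise. This applies to $C$, $c$, $O(\cdot)$, $\lesssim$ and $\asymp$. Levels $n$ always exceed a universal $n_0$. We write $f=f_\theta$, and $\|\cdot\|$ for the distance to $\Z$.

\section{Pseudo-Siegel bounds}\label{sec:input}

In this section $a_n=1$ for all large $n$. Then $Z=\Delta_\theta$ is a quasidisk whose boundary contains a full critical orbit $(c_j)_{j\in\Z}$. Let $\psi:\C\setminus\overline Z\to\C\setminus\overline\D$ be the Riemann map with $\psi(c_0)=1$. The main bubble is $-\overline Z$. Hyperbolic distances refer to $\C\setminus\overline Z$ or $\C\setminus\overline\D$.

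\begin{theorem}[{\cite{DL22}, \cite[\S\S3.1--3.3]{DLi}}]\label{thm:input}
The following hold with universal constants.
\begin{enumerate}
\item For every $k$, the points $\psi(c_{-j})$, $0\le j<q_k$, cut the circle into arcs, and adjacent arcs have comparable lengths. The largest length tends to $0$ uniformly as $k\to\infty$.
\item There is a closed quasidisk $\hat Z\supset\overline Z$ such that $\psi|_{\C\setminus\hat Z}$ extends to a uniformly quasiconformal homeomorphism of $\C$.
\item The bubble meets $\hat Z$ only at $0$, and $\dist(u,Z)\asymp|u|$ for $u\in-\overline Z$. The set $\psi(-\overline Z)$ has diameter $\asymp1$ and stays within bounded hyperbolic distance of the ray $(1,\infty)$.
\end{enumerate}
\end{theorem}

The disk $\hat Z$ is obtained by filling in the regions under certain hyperbolic geodesics \cite[\S2.1]{DLi}. For each of them there is $k$ such that the arc of $\partial Z$ under it is at distance at least $3\|q_k\theta\|$ from $\{c_{-j}:0\le j<q_k\}$, in the normalized invariant metric of $\partial Z$.

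\begin{lemma}\label{lem:safe}
For $i\in\{q_{n-1},q_n,q_n+q_{n-1}\}$, the geodesic ray from $c_i$ to $\infty$ avoids the interior of $\hat Z$, and $\dist(x,Z)\asymp|x-c_i|$ along it. Moreover $|c_{q_n}|\to0$ uniformly as $n\to\infty$.
\end{lemma}

\begin{proof}
If $k<n$, then $c_i$ is within $\|q_k\theta\|$ of $c_0$. If $k\ge n$, then $i\le2q_k$, so $c_i$ is within $2\|q_k\theta\|$ of some $c_{-j}$ with $0\le j<q_k$. Hence $c_i$ lies under none of the geodesics, and the ray meets none of them. Let $x$ be on the ray with $|\psi(x)|=1+t$. The part of the ray with $1+t/2\le|\psi|\le 1+t$ has diameter $\asymp|x-c_i|$ by (2), and $\asymp\dist(x,Z)$ by Koebe's theorem. The last claim follows from (1) and (2).
\end{proof}

\section{Almost invariant disks}\label{sec:disks}

Now let $\theta$ be any irrational. Fix $n$ and put
\[
 q=q_n,\qquad \theta^{(n)}=[0;a_1,\dots,a_n,1,1,\dots],\qquad \zeta_j=jq\theta^{(n)} .
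\]
Then $|\theta-\theta^{(n)}|\le q^{-2}$. In $\R/q\Z$, the points $\zeta_0,\dots,\zeta_{3q}$ are uniformly separated, any $q$ consecutive terms leave gaps of length at most $2$, and $\zeta_{q_{n-1}},\zeta_{q_n}=O(1)$.

\subsection{Comparison with a golden tail}

\begin{lemma}\label{lem:qc}
There are uniformly bounded, uniformly quasiconformal embeddings $m_0,\dots,m_{2q}$ of $\{\im\zeta>-1\}/q\Z$ into $\C\setminus\{\alpha\}$, tending to $\alpha$ at $i\infty$, such that:
\begin{enumerate}
\item $f(m_{k+1}(\zeta))=m_k(\zeta+\zeta_1)$ for $\im\zeta\ge0$, and $m_k(\zeta_j)=c_j$ for $0\le j\le3q$;
\item if $\im\zeta\ge C_0$, then for all $k,l$ we have $m_k(\zeta)=m_l(\zeta')$, where $\zeta'\in\UHP$ is within bounded hyperbolic distance of $\zeta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L:\UHP/q\Z\to\Delta_{\theta^{(n)}}\setminus\{\alpha\}$ be the conformal isomorphism with $L(0)=c_0$. It conjugates the translation by $\zeta_1$ to $f_{\theta^{(n)}}$. By Theorem \ref{thm:input}(1) for $k\ge n$, the boundary map $\psi\circ L$ is uniformly quasisymmetric on intervals of length at most $2$. The Beurling--Ahlfors formula therefore extends $L$ to a uniformly quasiconformal embedding of $\{\im\zeta>-1\}/q\Z$.

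By Proposition \ref{prop:gap}, the points $\alpha,c_0,\dots,c_{5q}$ of $f_\tau$ are distinct for $\tau$ in a half-plane $\{\im\tau>-c/q^2\}$. By S{\l}odkowski's theorem \cite{Slo}, their motion extends to a holomorphic motion $h_{0,\tau}$ of $\C$ based at $\theta^{(n)}$. Lift it repeatedly to holomorphic motions with $f_\tau\circ h_{k+1,\tau}=h_{k,\tau}\circ f_{\theta^{(n)}}$. For $k\le2q$ they all agree on $P=\{\alpha,c_0,\dots,c_{3q}\}$. The hyperbolic distance from $\theta^{(n)}$ to $\theta$ in the half-plane is bounded, so the maps $h_k=h_{k,\theta}$ are uniformly quasiconformal. Put $m_k=h_k\circ L$. This gives (1).

The map $h_l^{-1}\circ h_k$ is isotopic to the identity relative to $P$. By Teichm\"uller's displacement theorem, it moves points a bounded distance in the hyperbolic metric $\rho$ of $\C\setminus P$. If $\im\zeta=1$, there are $a,b\in P$ with $|L(\zeta)-a|\asymp|a-b|\asymp|L'(\zeta)|$. So $L^*\rho\gtrsim1$ on this line. Ahlfors' form of the Schwarz lemma then gives $L^*\rho\ge|d\zeta|/(\im\zeta+C)$ above the line, and (2) follows.
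\end{proof}

Write $m=m_{2q}$, $d_j=|c_{j+q}-c_j|$ for $0\le j\le 2q$, and $\ell=d_0$. The maps $m_k$ are uniformly quasisymmetric on rectangles of bounded size in $\{\im\zeta\ge-1/2\}$. So each $m_k$ sends pieces of unit size near $\zeta_j$ to sets of diameter $\asymp d_j$. Also $|c_i-c_j|\gtrsim d_j$ for $0\le i\le 3q$, $i\ne j$.

\subsection{The chart}

\begin{proposition}\label{prop:chart}
There are a Jordan disk $V=V_n\subset m(\UHP)\cup\{\alpha\}$ and a conformal isomorphism $\chi=\chi_n:\UHP/q\Z\to V\setminus\{\alpha\}$ such that:
\begin{enumerate}
\item for $0\le j\le2q$, the map $F_j=\chi^{-1}\circ f^j\circ\chi$ is defined for $\im Z>C$, and $F_j(Z)=Z+jq\theta+O(1)$;
\item if $\chi(Z)=m(\zeta)$, then $|Z-\zeta|\lesssim\im\zeta\asymp1+\im Z$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $w:\UHP\to\UHP$ be a quasiconformal homeomorphism, commuting with the translation by $q$, such that $w\circ m^{-1}$ is conformal. Let $\zeta=x+it$ with $t\ge C_0\ge4$. By Lemma \ref{lem:qc}, $f^j(m(\zeta))=m(\zeta^j)$, where $\zeta^j$ is within bounded hyperbolic distance of $\zeta+\zeta_j$. We average along the orbit:
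\[
 \Psi(m(\zeta))=\frac1q\sum_{j=0}^{q-1}\bigl(w(\zeta^j)-\zeta_j\bigr).
\]
This defines a holomorphic map of degree one from $m(\{t>C_0\})$ to $\C/q\Z$.

Let $I_j=[x+\zeta_j,x+\zeta_j+t]$. Then $\im w(\zeta^j)\asymp|w(I_j)|$ and $|w(\zeta^j)-w(x+\zeta_j)|\lesssim|w(I_j)|$. The intervals $I_j$ cover $\R/q\Z$ with multiplicity $\asymp t$, so the average of $|w(I_j)|$ is $\asymp t$. The periodic function $w(x)-x$ has variation at most $2q$. By the Denjoy--Koksma inequality, the average of $w(x+\zeta_j)-\zeta_j$ equals $x+\mathrm{const}+O(1)$. After subtracting a real constant from $\Psi$,
\[
 |\Psi(m(\zeta))-\zeta|\lesssim t,\qquad \im\Psi(m(\zeta))\asymp t .
\]
By the argument principle, $\Psi$ takes each value with $\im Z>C_1$ exactly once. Put $\chi(Z)=\Psi^{-1}(Z+iC_2)$ with $C_2\gg C_1$. This gives (2).

For $j\le2q$, the function $\Psi\circ f^j-\Psi-\zeta_j$ is $O(1)$ on the $m$-image of a horizontal line of large universal height. It is holomorphic and bounded above that line, hence $O(1)$ there. Since $|\zeta_j-jq\theta|\le2$, we obtain (1).
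\end{proof}

For $x=\chi(Z)$, define the \emph{height} $y(x)=y_n(x)=\im Z$ and the \emph{cell size} $s(x)=s_n(x)=|\chi'(Z)|$. Set $y(\alpha)=\infty$, $y=0$ outside $V$, and $V^t=V_n^t=\{y>t\}$. The map $\chi$ is univalent on the disk $D(Z,\min(\im Z,q/2))$, so it is nearly affine on disks of much smaller radius. Since $0\notin V$, Koebe's theorem gives
\begin{equation}\label{eq:koebe}
 s(x)\lesssim\frac{\dist(x,\partial V)}{y(x)}\le\frac{|x|}{y(x)} .
\end{equation}
Below, $M$ is a large universal constant.

\begin{lemma}\label{lem:cells}
\begin{enumerate}
\item If $j\le q$, $q\|j\theta\|\le D$ and $\im Z\ge M(D)$, then $F_j(Z)=Z+jq\theta+O((1+D)/\im Z)$.
\item If $x\in V_n^M$, then $|f^{q_n}(x)-x|\lesssim s_n(x)$. If $k>n$ and $x\in V_k^M$, then $|f^{q_n}(x)-x|\gtrsim s_k(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose the lift of $F_j$ for which $u=F_j-\mathrm{id}$ is $O(1+D)$. Cauchy's estimate gives $F_i'=1+O(1/\im Z)$ for $i\le q$. Since $F_i$ and $F_j$ commute,
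\begin{equation}\label{eq:inv}
 u(F_i(Z))=F_i(Z+u(Z))-F_i(Z)=u(Z)\bigl(1+O(1/\im Z)\bigr).
\end{equation}
The points $F_i(Z)$ come within $O(1)$ of every point of the horizontal line through $Z$, and $u'=O(1/\im Z)$. So $u$ oscillates by $O((1+D)/\im Z)$ on this line. Its mean is $u(i\infty)\equiv jq\theta \pmod q$. This proves (1).

In the chart $\chi_n$, the map $f^{q_n}$ moves points by $O(1)$. In the chart $\chi_k$ it moves points by at least $1/4$. This follows from $q_k\|q_n\theta\|>1/2$, together with (1) or Proposition \ref{prop:chart}(1). Koebe's theorem gives (2).
\end{proof}

The disk $V$ is essentially maximal.

\begin{lemma}\label{lem:max}
Let $U\ni\alpha$ be a bounded simply connected domain containing no critical point of $f^q$. Let $G_U$ be its Green function with pole at $\alpha$. Then $\frac q{2\pi}G_U\le y+C$.
\end{lemma}

\begin{proof}
Extend $g=\frac q{2\pi}G_U$ by zero, and let $\mu$ be its maximum on $\{y=1\}$, attained at $m(\zeta)$. The maximum principle gives $g\le\mu+y$ everywhere. The points $m(-\zeta_j)$, $0\le j<q$, are critical for $f^q$. Take a rectangle $\Pi$ of bounded size containing $\zeta$ and some $-\zeta_j$ well inside. On $m(\Pi)$ we have $g\le\mu+C$, and $g$ vanishes on a continuum joining $m(-\zeta_j)$ to $\partial m(\Pi)$. This continuum has harmonic measure at least $c$ seen from $m(\zeta)$. Hence $\mu\le(1-c)(\mu+C)$.
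\end{proof}

\section{From one level to the next}\label{sec:levels}

Put $a=a_{n+1}$. Let $v=F_q-\mathrm{id}$, for the lift with $v=O(1)$, and let $S(t)=\max_{\im Z=t}|v(Z)|$.

\subsection{The displacement}

\begin{lemma}\label{lem:v}
For $t\ge M$ we have $e^{-Ct}\lesssim S(t)\lesssim a^{-1}+e^{-ct}$. Moreover, let $R$ be fixed and $\im Z\ge M(R)$. Then every continuum of diameter at least $1/2$ in $D(Z,R)$ has a point $Z_0$ such that $|v(Z_0)|\asymp S(\im Z)$ and $|v/v(Z_0)-1|<1/100$ on $D(Z_0,c)$, with constants depending on $R$.
\end{lemma}

\begin{proof}
Near the line $\im Z=t+h$ we have $|v'|\lesssim S(t)/h$. By \eqref{eq:inv}, the oscillation of $v$ on that line is $O(S(t)/h)$. The mean of $v$ has modulus $q\|q\theta\|<1/a$. So $S(t+h)\le1/a+S(t)/2$ for a universal $h$, which gives the upper bound.

Let $t_0$ be a universal height above which $v$ is defined. Take a square $\Pi\subset\UHP$ of large universal size with base centered at $0$. Since $f^q(m(\zeta))=m_q(\zeta+\zeta_q)$, the function $f^q-\mathrm{id}$ is $O(\ell)$ on $m(\Pi)$. It has modulus $\ell$ at $m(0)=0$. By H\"older continuity of $m$ and $m_q$, it has modulus at least $\ell/2$ at $m(ic)$. The two constants theorem gives $S(t_0+1)\gtrsim1$. As $\log S$ is convex and $S(t_0)\lesssim1$, it follows that $S(t+1)\gtrsim S(t)$ for all $t\ge t_0$. This gives the lower bound.

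Finally, the functions $v(Z+\cdot)/S(\im Z)$ are uniformly bounded on any fixed disk. By \eqref{eq:inv}, they are not uniformly small on $D(0,C)$. So they lie in a compact family of nonzero holomorphic functions, and the last claim follows.
\end{proof}

\begin{lemma}\label{lem:linear}
There is a universal $C_3$ such that
\[
 \frac{y_{n+1}}{q_{n+1}}\ge\frac{y_n-C_3(1+\log a_{n+1})}{q_n}.
\]
\end{lemma}

\begin{proof}
Let $t=C(1+\log a)$ with $C$ large. Above height $t/2$ we have $|v|\lesssim1/a$. So $a+1$ iterates of $F_q$ change the height by $O(1)$, and $f^j(V_n^t)\subset V_n$ for $j\le q_{n+1}$. Thus $V_n^t$ contains no critical point of $f^{q_{n+1}}$. Apply Lemma \ref{lem:max} at level $n+1$ with $U=V_n^t$.
\end{proof}

\subsection{Fingers and fjords}
First observe that, for $t\ge M$ and $q_{n+1}\gg t$,
\begin{equation}\label{eq:reach}
 V_{n+1}^t\text{ contains a point with }y_n\le C(t).
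\end{equation}
Indeed, the point $x=\chi_{n+1}(i(t+1))$ has $|x|\le C(t)s_{n+1}(x)$ by Proposition \ref{prop:chart}(2). If $y_n(x)>M$, then Lemma \ref{lem:cells}(2) and \eqref{eq:koebe} give $s_{n+1}(x)\lesssim|x|/y_n(x)$.

\begin{lemma}\label{lem:fingers}
There are universal $M_1$ and $M_2$ with the following property. Let $\im Z=t\ge M_1$.
\begin{enumerate}
\item The disk $D(Z,C)$ contains a disk of radius $c$ on which $y_{n+1}\circ\chi_n\gtrsim\min(a,e^{ct})$.
\item If $V_n^{t+1}\not\subset V_{n+1}^M$, then $D(Z,C)$ contains a disk of radius $c$ on which $y_{n+1}\circ\chi_n\le M_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Phi=\chi_{n+1}^{-1}\circ\chi_n$. By Lemma \ref{lem:cells}(1), in the chart $\chi_{n+1}$ the map $f^q$ is close to the translation by a real number $\omega$ with $1/2<|\omega|<1$. Computing $f^q(x)-x$ in both charts, we find
\[
 |\Phi'v/\omega-1|<1/100\qquad\text{wherever both heights are at least }M .
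\]
On a disk $D(Z_0,c)$ as in Lemma \ref{lem:v}, the gradient of $\im\Phi$ is therefore nearly constant wherever $\im\Phi\ge M$. So there is a right-angled cone of \emph{upward} directions with this property: along an upward segment starting in $\{\im\Phi>M\}$, the function $\im\Phi$ remains defined and increases at rate $\asymp1/S(t)$.

Choose $M_2$ so that $f^j(V_{n+1}^{M_2})\subset V_{n+1}^M$ for $j\le q$.

By \eqref{eq:reach}, the set $\chi_n^{-1}(V_{n+1}^{M_2})$ contains an arc of diameter $1$ at height $t+O(1)$. Some $F_j$ moves it into $D(Z,C)$, where it lies in $\{\im\Phi>M\}$. Choose $Z_0$ on the image by Lemma \ref{lem:v}. The upward cone at $Z_0$ contains a disk of definite radius with $\im\Phi\gtrsim1/S(t)$. This proves (1).

In (2), the complement of $V_{n+1}^M$ is path connected and unbounded. So in the chart $\chi_n$ it also contains such an arc. Pull the arc back into $D(Z,C)$ by some $F_j$. The preimage avoids $\{\im\Phi>M_2\}$. Choose $Z_0$ on it. Then the downward cone at $Z_0$ avoids $\{\im\Phi>M_2\}$ within $D(Z_0,c)$.
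\end{proof}

\subsection{Capture}
Assume that $\Delta=\Delta_\theta$ exists, as it does for every $\theta$ to which this subsection is applied. Define
\begin{align*}
 G(n,Y)&=\{x\in\Delta:\ y_i(x)\ge2^{(i-n)/4}\,Y/8\ \text{ for all }i\ge n\},\\
 E(n,Y)&=G(n,Y)\cap\{y_n\le2Y\}.
\end{align*}
For fixed $Y$, the sets $E(n,Y)$ and $E(n',Y)$ are disjoint when $|n-n'|>16$. We call the pair $(n,Y)$ \emph{$\delta$-good} if
\[
 \area\bigl(G(n,Y)\cap D(x,s_n(x)/\delta)\bigr)\ge\delta\,s_n(x)^2\qquad\text{for all }x\in V_n^Y\setminus\{\alpha\}.
\]

\begin{lemma}\label{lem:capture}
There is a universal $c_1\in(0,1)$, and for every $\delta>0$ there are $\delta',Y_0>0$, such that the following holds when $Y,q_n\ge Y_0$. Let $k\ge n$ be the first index with
\begin{equation}\label{eq:toss}
 C_3(1+\log a_{k+1})>\tfrac1{100}\,Y\sqrt{q_k/q_n}\,.
\end{equation}
\begin{enumerate}
\item If there is no such index, then $V_n^{Y/2}\subset G(n,Y)$, and $(n,Y)$ is $1$-good.
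\item Otherwise put $Y'=\exp\bigl(c_1Y\sqrt{q_k/q_n}\bigr)$. Then $a_{k+1}\ge Y'$. If $(k+1,Y')$ is $\delta$-good, then $(n,Y)$ is $\delta'$-good.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $q_{i+2}\ge2q_i$, we have $\sum_{i\ge n}\sqrt{q_n/q_i}<7$. Summing Lemma \ref{lem:linear}, we get on $V_n^{Y/2}$
\begin{equation}\label{eq:run}
 y_i\ge\frac Y4\,\frac{q_i}{q_n}\ge2^{(i-n)/4}\,\frac Y8\qquad(n\le i\le k).
\end{equation}
In case (1) this holds for all $i\ge n$. Then $V_n^{Y/2}$ is a connected neighborhood of $\alpha$ consisting of points with bounded orbits, so it lies in $\Delta$.

In case (2), let $x\in V_n^Y$ and $x'\in D(x,s_n(x))$. By \eqref{eq:run} and Lemma \ref{lem:fingers}(1), within distance $O(s_k(x'))$ of $x'$ there is a disk of radius $\asymp s_k(x')$ contained in $V_{k+1}^{Y'}$, provided $c_1$ is small. Lemma \ref{lem:cells}(2) gives $s_{k+1}\lesssim s_k(x')$ on this disk, and $s_k(x')\lesssim s_n(x)$. Apply the Vitali covering lemma first to this disk and then to $D(x,s_n(x))$. We find that $G(k+1,Y')$ has area at least $\delta's_n(x)^2$ in $D(x,s_n(x)/\delta')$. For large $Y_0$ the last disk lies in $V_n^{Y/2}$, and $Y'\ge2^{(k+1-n)/4}Y$. So by \eqref{eq:run} these points belong to $G(n,Y)$.
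\end{proof}

\section{Rings around the postcritical set}\label{sec:rings}

\subsection{Construction}
Given a continuum $H\ni0$, call a path \emph{short} if its length in the metric $|dz|/\dist(z,H)$ is bounded. Call $z\ne0$ a \emph{cone point} if $\dist(z,H)\gtrsim|z|$ and every $u\in-H$ with $|u|\asymp|z|$ is joined to $z$ by a short path. Put $Q=q_n+q_{n-1}$.

\begin{proposition}\label{prop:ring}
For every irrational $\theta$ there is a continuum $H=f(H)$, containing $\alpha$ and the critical orbit, such that all nonzero points of $-H$ are cone points. For every $n$ there is a closed rectifiable curve $\Gamma$ whose winding number $\iota=\iota_n=\ind_\Gamma$ has the following properties.
\begin{enumerate}
\item $\iota=1$ on $H$. The curve $\Gamma$ consists of arcs $\gamma_1,\dots,\gamma_Q$, arranged in the cyclic order of the $\zeta_j$, and $|x-c_j|\lesssim d_j\lesssim\dist(x,H)$ for $x\in\gamma_j$.
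\item If $|z|\ge C\ell$, then $\iota(f(z))=\iota(z)+\iota(-z)$.
\item If $\iota(f(z))\ne\iota(z)$, then $z$ is a cone point and $|z|\gtrsim\ell$.
\end{enumerate}
\end{proposition}

\begin{proof}
It is enough to treat $\theta$ as in Section \ref{sec:input}, with $H=\overline Z$. For general $\theta$, apply that case to $\theta^{(k)}$ and pass to subsequential limits of the closed Siegel disks and of the curves as $k\to\infty$.

Among $c_1,\dots,c_Q$, the neighbors of $c_Q$ on $\partial Z$ are $c_{q_{n-1}}$ and $c_{q_n}$. The mutual distances of these three points are $\asymp d_Q\asymp\ell$. Let $\epsilon>0$ be small, and take $b_Q$ on the geodesic ray from $c_Q$ with $|b_Q-c_Q|=\epsilon d_Q$. For $1\le j\le Q$, the branch of $f^{j-Q}$ sending $c_Q$ to $c_j$ is univalent on $D(c_Q,cd_Q)$. By Lemma \ref{lem:qc}(1) its derivative at $c_Q$ is $\asymp d_j/d_Q$. By Lemma \ref{lem:safe}, the image $b_j$ of $b_Q$ satisfies
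\[
 |b_j-c_j|\asymp\dist(b_j,Z)\asymp\epsilon d_j .
\]
In the coordinate $\psi$, this branch extends univalently by reflection across the arc between the two neighbors of $c_Q$. So for small $\epsilon$, the point $b_j$ is within hyperbolic distance $1$ of the geodesic ray from $c_j$. Also, since $d_j\lesssim|c_j|$, Theorem \ref{thm:input}(3) shows that $-b_j$ is within hyperbolic distance $1$ of $-c_j$. Fix such a universal $\epsilon$.

By Lemma \ref{lem:safe} and Theorem \ref{thm:input}(2), the distances of $\psi(b_Q)$, $\psi(b_{q_n})$, $\psi(b_{q_{n-1}})$ to the circle are comparable, and they dominate the mutual distances of these points. So the shortest geodesics from $b_Q$ to $b_{q_n}$ and to $b_{q_{n-1}}$ have bounded length. Pull back the first $q_n-1$ times and the second $q_{n-1}-1$ times along $\partial Z$. The arcs of $\partial Z$ under the resulting $Q$ \emph{edges} form the partition of $\partial Z$ by $c_1,\dots,c_Q$. So the edges form a closed curve $\Gamma$ winding once around $Z$. They have bounded hyperbolic length by the Schwarz lemma. This gives (1).

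We have $\iota\circ f=\ind_{f^{-1}\Gamma}$. The closed curve $f^{-1}\Gamma$ consists of the edges not ending at $b_Q$, their negatives, and the four lifts of the two edges ending at $b_1$. Since $d_1=\ell^2$, the cycle $f^{-1}\Gamma-\Gamma-(-\Gamma)$ is supported in $D(0,C\ell)$. This gives (2).

Each point of the cycle $f^{-1}\Gamma-\Gamma$ is within bounded hyperbolic distance of some $-b_j$, hence of $-\overline Z$. So $\psi$ sends this cycle into a sector
\[
 \Sigma=\{x:\ |\arg x|\le C(|x|-1)\le C^2\}.
\]
The cycle has winding number $0$ on $\overline Z$ and near $\infty$. Any point outside $\Sigma$ can be joined radially to the circle or to $\infty$ without meeting $\Sigma$. Hence $\iota(f(z))\neq\iota(z)$ implies $\psi(z)\in\Sigma$. Such a point $z$ is within bounded hyperbolic distance of $-\overline Z$. By Theorem \ref{thm:input}(2),(3), points of $-\overline Z$ with comparable moduli are at bounded hyperbolic distance. So $z$, like every nonzero point of $-\overline Z$, is a cone point.

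Finally, (1) and the separation of the $c_j$ show that $\Gamma$ avoids $D(0,c\ell)$ and $D(c_1,c\ell^2)$. So $\iota=1$ on both disks, and $|z|\gtrsim\ell$ in (3).
\end{proof}

The set $H$ is connected and invariant, and it joins $\alpha$ to $0\notin V$. By Proposition \ref{prop:chart}(1), it meets $\chi(D(Z,C))$ whenever $\im Z>C$. Thus $\dist(x,H)\lesssim s(x)$ on $V^C$. For large universal $M$ we deduce:
\begin{equation}\label{eq:deep}
 V^{M/2}\text{ contains no cone point and is disjoint from }\Gamma .
\end{equation}
Indeed, cone points and points of $\Gamma$ satisfy $\dist(x,H)\gtrsim\dist(x,\C\setminus V)$, which is incompatible with \eqref{eq:koebe} at large heights. In particular $\iota=1$ on $V^{M/2}$, and $-V^{M/2}$ is disjoint from $H$.

\subsection{Crossings}
We ignore the null set of points whose orbits meet one of the countably many curves in this section. We say that $z$ \emph{visits} $w\in V^M$ if either $|z-w|\lesssim s(w)$, or some iterate of $z$ is joined to $-w$ by a short path of Euclidean length $O(s(w))$.

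\begin{lemma}\label{lem:cross}
\begin{enumerate}
\item If $\iota(f^t(z))\neq0$ for some $t\ge0$, then $z$ visits a point of $V^M$.
\item If $\iota(z)\ne0$ and $\iota(f^t(z))=0$ for some $t>0$, then $z$ visits a point of $V^M$ of bounded height.
\end{enumerate}
\end{lemma}

\begin{proof}
For $1\le j\le Q$ choose $w_j\in H\cap V^M$ with $\chi^{-1}(w_j)=\zeta_j+O(1)$. Then $|w_j-c_j|\lesssim d_j\asymp s(w_j)\lesssim|w_j|$. Cut $\partial V^M$ at the points $\chi(\zeta_j+iM)$, and join these points to the corresponding vertices of $\Gamma$, detouring around $0$. We obtain closed curves
\[
 L_j\subset\{x:\ |x-c_j|\le Cd_j,\ |x|\ge d_j/C\}\qquad\text{with}\qquad \iota=\mathbf 1_{V^M}+\sum_j\ind_{L_j}.
\]
So if $\iota(z)\ne0$, then $z\in V^M$ or $|z-w_j|\lesssim s(w_j)$ for some $j$.

In the remaining cases, replace $z$ by an iterate so that exactly one of $\iota(z)$, $\iota(f(z))$ vanishes; in (2) it is the second. Then $z$ is a cone point and $r=|z|\gtrsim\ell$.

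We claim that $z$ visits $w_j$ whenever $d_j\lesssim r$ and one of $\pm z$ is within $O(d_j)$ of $w_j$. If $d_j\asymp r$, then $|w_j|\asymp r$, and we use the definition of a cone point. If $d_j\ll r$, then the point near $w_j\in H$ must be $-z$, and we use the segment from $z$ to $-w_j$.

If $r\le C\ell$, the claim applies with $j=Q$. Otherwise Proposition \ref{prop:ring}(2) gives $\iota(z)\ne\iota(-z)$. Suppose $-z\in V^M$. Then $z$ visits $-z$. In case (2) its height is bounded, since otherwise $f(z)\in V^M$ and $\iota(f(z))=1$. Suppose $-z\notin V^M$. Since $z\notin V^M$ by \eqref{eq:deep}, some $L_j$ has different winding numbers at $z$ and $-z$. This curve meets $\overline{D(0,r)}$, so $d_j\lesssim r$, and the claim applies.
\end{proof}

For $E\subset\Delta$, let $\widetilde E=E\cup\bigcup_{t\ge0}f^{-t}(-E)$. This is the set of points whose orbits first enter $\Delta$ in $E$. For fixed $Y$,
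\begin{equation}\label{eq:overlap}
 \sum_n\area\widetilde E(n,Y)\le17\area K_\theta\lesssim1 .
\end{equation}

\begin{lemma}\label{lem:transfer}
Let $(n,Y)$ be $\delta$-good, with $Y$ and $q_n$ large in terms of $\delta$.
\begin{enumerate}
\item The points that visit some $w$ with $y(w)\le Y$ lie in a set of area at most $C(\delta)\,Y^{C}\area\widetilde E(n,Y)$.
\item If $z$ visits some $w$ with $y(w)>Y$, then there is a disk centered at $z$ in which $\widetilde\Delta$ has density at least $c(\delta)$, and on which $f,\dots,f^{q_n}$ are uniformly bounded.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w=\chi(Z)$. If $|z-w|\lesssim s(w)$, put $g=\chi$. Otherwise continue the inverse branch along the short path and put $g=f^{-t}\circ(-\chi)$. All critical values of $f^t$ lie in $H$. So by \eqref{eq:deep} and Koebe's theorem, $|g(Z)-z|\lesssim|g'(Z)|$. Moreover $g$ continues along the vertical ray above $Z$, and it is univalent on $D(Z',\min(\im Z',q)/2)$ for each $Z'$ on that ray.

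In (2), $g$ is nearly affine on a disk about $Z$ of radius much larger than $1/\delta$. The disk $D(z,C|g'(Z)|/\delta)$ has the required properties.

In (1), take $Z'$ above $Z$ at height $Y+1$. Between $Z$ and $Z'$ the derivative of $g$ varies by a factor at most $Y^C$. So $\widetilde E(n,Y)$ has density at least $c(\delta)Y^{-C}$ in some disk centered at $z$. Apply the Hardy--Littlewood maximal inequality.
\end{proof}

\section{Zero area}

Assume \eqref{eq:class}. Then $\log q_{n+1}\le\sqrt{q_n}$ for large $n$, so $\theta$ is a Brjuno number and $\Delta$ exists. Put $\kappa=k+2$ and $L=\log^{(\kappa)}$. For large $n$,
\begin{equation}\label{eq:L}
 L(q_{n+1})\le2L(q_n)\qquad\text{and}\qquad L(q_n)\le2\log n .
\end{equation}

\begin{lemma}\label{lem:good}
There are $\Lambda$ and $\delta$, depending only on $\kappa$, such that $(n,Y)$ is $\delta$-good whenever $n$ is large and $Y\ge\Lambda L(q_n)$.
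\end{lemma}

\begin{proof}
Let $\Lambda=(3/c_1)^\kappa$, $\Lambda_i=(c_1/2)^i\Lambda$ and $\varphi_i(q)=\exp^{(i)}(\Lambda_iL(q))$ for $0\le i<\kappa$. Each $\varphi_i(q)/\sqrt q$ is eventually decreasing. Suppose that $Y\ge\varphi_i(q_n)$, and that \eqref{eq:toss} first holds at an index $l\ge n$. Then $Y\sqrt{q_l/q_n}\ge\varphi_i(q_l)$, so
\[
 q_{l+1}\ge Y'\ge\exp^{(i+1)}\bigl(c_1\Lambda_iL(q_l)\bigr).
\]
For $i=\kappa-1$ this contradicts \eqref{eq:L}, because $c_1\Lambda_{\kappa-1}>2$. For $i<\kappa-1$, together with \eqref{eq:L} it gives $Y'\ge\varphi_{i+1}(q_{l+1})$. Starting from $i=0$, we therefore reach case (1) of Lemma \ref{lem:capture} after fewer than $\kappa$ applications of case (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
For a large integer $T$ let $Y=2\Lambda\log(2T)$. By Lemma \ref{lem:good}, $(n,Y)$ is $\delta$-good for $T\le n\le2T$. By \eqref{eq:overlap}, one such $n$ has $\area\widetilde E(n,Y)\lesssim1/T$. Let $X_T$ be the set given by Lemma \ref{lem:transfer}(1) for this $n$. Then
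\[
 \area X_T\le C(\kappa)\,(\log T)^C/T\longrightarrow0 .
\]

Almost every $z\in J_\theta$ is a density point of $J_\theta$, and by Lyubich's theorem \cite{Lyu} its orbit converges to the postcritical set. Since $\iota_n=1$ near $H$, Lemma \ref{lem:cross}(1) shows that $z$ visits some $w\in V_n^M$. Suppose $y_n(w)>Y$ for infinitely many $T$. The disks in Lemma \ref{lem:transfer}(2) then shrink to $z$, because $z$ is on the boundary of the basin of infinity. The Fatou set has definite density in them, a contradiction. So $z\in X_T$ for all large $T$. By Fatou's lemma, $\area J_\theta=0$.
\end{proof}

\section{Positive area}\label{sec:positive}

\subsection{Arithmetic}
Let $x_0=\theta$, $x_{i+1}=\{1/x_i\}$, $\beta_i=x_0\cdots x_i$ and $\beta_{-1}=1$. Let
\[
 B_i(\theta)=\sum_{j<i}\beta_{j-1}\log(1/x_j),
\]
and let $B=\lim B_i$ be the Brjuno function. Let $r(\theta)$ be the conformal radius of $\Delta_\theta$, with $r(\theta)=0$ if there is no Siegel disk. We use two theorems.

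\emph{Buff and Ch\'eritat \cite{BC06}.} There is a continuous function $\Upsilon$ on $\R$ with $r=e^{\Upsilon-B}$. In particular $r$ is upper semicontinuous.

\emph{Yoccoz \cite{Yoc}.} Given $\nu\ge0$, put $R_\nu=0$ and, for $i\ge\nu$,
\[
 R_{i+1}=\begin{cases}e^{R_i},&R_i\le\log(1/x_i),\\ \bigl(R_i-\log(1/x_i)+1\bigr)/x_i,&R_i\ge\log(1/x_i).\end{cases}
\]
A Brjuno number is a Herman number if and only if for every $\nu$ there is $i\ge\nu$ with $R_i\ge B(x_i)$.

Put $u_i^\nu(\theta)=\beta_{i-1}R_i+B_i(\theta)$, so that
\[
 u_i^\nu(\theta)-B(\theta)=\beta_{i-1}\bigl(R_i-B(x_i)\bigr).
\]
The function $u_i^\nu$ is continuous at irrationals. It increases with $i$, because $e^R$ lies above its tangent lines. For $\theta$ of bounded type we have $R_i\to\infty$, and so
\[
 e_\nu(\theta):=\min\Bigl(1,\ \sup_iu_i^\nu(\theta)-B(\theta)\Bigr)>0 .
\]

\subsection{One perturbation}
For $\rho<r(\theta)$, let $\Delta_\theta(\rho)$ be the invariant subdisk of conformal radius $\rho$. Define
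\[
 \mu_\theta(\rho)=\area\bigcup_{t\ge0}f_\theta^{-t}\bigl(\Delta_\theta(\rho)\bigr).
\]
This is continuous and increasing in $\rho$, and tends to $0$ with $\rho$.

Fix $\theta$ of bounded type and radii $\rho<\rho'<r(\theta)$. Put $t=\log(r(\theta)/\rho)$, $t'=\log(r(\theta)/\rho')$ and
\[
 \theta_n=\bigl[0;a_1,\dots,a_n,\lceil e^{tq_n}\rceil,N,N,\dots\bigr].
\]
In this subsection all charts and rings, and the number $q_{n+1}$, refer to $\theta_n$. Limits are taken as $n\to\infty$.

We have $B_n(\theta_n)\to B(\theta)$ and $B(\theta_n)\to B(\theta)+t$. So $r(\theta_n)\to\rho$, and the normalized linearizing maps of $f_{\theta_n}$ converge to that of $f_\theta$ on $D(0,\rho)$.

On compact subsets of $\Delta_\theta$, in the linearizing coordinate, $f_{\theta_n}$ differs from a rotation by $O(q_n^{-2})$. So its first $q_n$ iterates have no critical points there, as observed by Jellouli \cite{Jel}. By Lemma \ref{lem:max},
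\begin{equation}\label{eq:high}
 \min_{n/2\le l\le n}y_l\to\infty\quad\text{uniformly on compact subsets of }\Delta_\theta .
\end{equation}
Any Carath\'eodory limit of $V_n$ thus contains $\Delta_\theta$. It is also contained in $K_\theta$, so it equals $\Delta_\theta$. Hence $y_n/q_n\to G_{\Delta_\theta}/2\pi$, and $q_ns_n$ has a positive limit, locally uniformly on $\Delta_\theta\setminus\{\alpha\}$.

\begin{lemma}\label{lem:exits}
Let $X\subset\Delta_\theta$ be compact. The area of the set of $z\in X$ whose $f_{\theta_n}$-orbit is unbounded or meets $-X$ tends to $0$.
\end{lemma}

\begin{proof}
Let $n/2\le l\le n$. By \eqref{eq:high} and \eqref{eq:deep}, $\iota_l=1$ on $X$ and on $f_{\theta_n}(X)$. By Proposition \ref{prop:ring}(2) and Lemma \ref{lem:safe}, $\iota_l=0$ on $-X$. So by Lemma \ref{lem:cross}(2), each point in question visits a point of bounded height at every such level $l$.

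Fix $Y$ large in terms of $\theta$ and $N$. Then \eqref{eq:toss} can hold only at the index $n$. So Lemma \ref{lem:capture} shows that all these pairs $(l,Y)$ are $\delta$-good, with a universal $\delta$. By Lemma \ref{lem:transfer}(1) and \eqref{eq:overlap}, the area is $O(Y^C/n)$.
\end{proof}

Let $D_n=\Delta_{\theta_n}(\rho_n')$ be the largest invariant subdisk of $\Delta_{\theta_n}$ contained in $\Delta_\theta(\rho')$. Put $t_n'=\log(r(\theta_n)/\rho'_n)$.

\begin{proposition}\label{prop:perturb}
There are universal $\delta_*,c_*\in(0,1)$ such that:
\begin{enumerate}
\item $\liminf\area K_{\theta_n}\ge\area K_\theta$;
\item $\limsup\mu_{\theta_n}(\rho^-)\le\mu_\theta(\rho)$ for every $\rho^-<\rho$;
\item $\limsup\mu_{\theta_n}(\rho_n')\le\delta_*\mu_\theta(\rho)+(1-\delta_*)\mu_\theta(\rho')$;
\item if $t'\le c_*\min(t,e_\nu(\theta))$, then $t_n'>0$ for large $n$, and $t_n'/e_\nu(\theta_n)\to0$.
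\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{lem:capture}(1), $V_{n+1}^{Y}\subset\Delta_{\theta_n}$ for some $Y=Y(N)$. Together with Lemma \ref{lem:max}, this shows that $\frac{q_{n+1}}{2\pi}G_{\Delta_{\theta_n}}$ and $y_{n+1}$ differ by at most $C(N)$. By \eqref{eq:reach} and \eqref{eq:high}, for any fixed height $h$ the set $V_{n+1}^h$ is eventually not contained in $\Delta_\theta(\rho')$. So for large $n$ we have $t_n'>0$, $D_n\subset V_{n+1}^{M_2}$, and $\overline{D_n}$ meets $\partial\Delta_\theta(\rho')$. Also, the conformal radius of $V_{n+1}^M$ tends to $\rho$.

If $x$ lies in a compact subset of $\Delta_\theta\setminus\overline{\Delta_\theta(\rho)}$, then the conformal radius of $V_n^{y_n(x)+1}$ stays a definite amount above $\rho$. So Lemma \ref{lem:fingers}(2) applies at $x$, and it gives a disk of radius $\asymp s_n(x)$ near $x$ that is disjoint from $D_n$. Consequently every weak limit of $\mathbf 1_{D_n}$ is at most
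\[
 \delta_*\mathbf 1_{\Delta_\theta(\rho)}+(1-\delta_*)\mathbf 1_{\Delta_\theta(\rho')} .
\]

An orbit that starts outside $D_n$ can enter it only through $-D_n$. By Lemma \ref{lem:exits}, the same bound therefore holds on $\Delta_\theta$ for the indicator of $\bigcup_jf_{\theta_n}^{-j}(D_n)$. Each other bounded Fatou component of $f_\theta$ is mapped conformally onto $\Delta_\theta$ by a fixed iterate. Since the perturbed iterates converge, the bound pulls back to that component. Finally $\limsup K_{\theta_n}\subset K_\theta$, and $\area J_\theta=0$ by Theorem \ref{thm:A}. This proves (3). The same argument proves (1). It also proves (2), because $\Delta_{\theta_n}(\rho^-)\subset\Delta_\theta(\rho)$ for large $n$.

For (4), write $q=q_n$. Near $\partial\Delta_\theta(\rho')$, the set $\chi_n^{-1}(D_n)$ contains an arc of diameter $1$ at height at most $t'q$. By Lemma \ref{lem:v} there is $x\in D_n$ with $|f^q_{\theta_n}(x)-x|\ge e^{-Ct'q}$ for large $n$. On $\Delta_{\theta_n}$, the map $f_{\theta_n}^q$ is a rotation by an angle $O(1/q_{n+1})$. By Koebe's theorem, either $q_{n+1}t_n'\lesssim1$ or $|f_{\theta_n}^q(x)-x|\lesssim1/(q_{n+1}t_n')$. In both cases
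\begin{equation}\label{eq:depth}
 q_{n+1}t_n'\lesssim e^{Ct'q}.
\end{equation}

On the other hand, $u_n^\nu(\theta_n)\ge u_i^\nu(\theta_n)\to u_i^\nu(\theta)$ for every fixed $i$. Since $B_n(\theta_n)\to B(\theta)$, the number $R_n$ of $\theta_n$ is at least $(e_\nu(\theta)-o(1))q$. Now $R_{n+1}\ge\min(e^{R_n},1/x_n)$, while $B(x_{n+1})$ is bounded and $\beta_n\ge1/(2q_{n+1})$. Hence, for large $n$,
\[
 q_{n+1}\,e_\nu(\theta_n)\ge\exp\bigl(\tfrac12\min(t,e_\nu(\theta))\,q\bigr).
\]
Comparing with \eqref{eq:depth} gives (4) for small $c_*$.
\end{proof}

\subsection{Many perturbations}
Let $\mathcal B$ be the set of numbers of bounded type with all partial quotients at least $N$.

\begin{lemma}\label{lem:stage}
Let $\theta\in\mathcal B$, $\sigma<r(\theta)$, $\mu_\theta(\sigma)<b$, $\nu\ge0$ and $\epsilon>0$. There are $\tilde\theta\in\mathcal B$ and $\tilde\sigma\in(\sigma,r(\tilde\theta))$ such that
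\begin{gather*}
 |\tilde\theta-\theta|<\epsilon,\qquad \area K_{\tilde\theta}>\area K_\theta-\epsilon,\qquad \mu_{\tilde\theta}(\tilde\sigma)<b,\\
 \log\bigl(r(\tilde\theta)/\tilde\sigma\bigr)<\min\bigl(\epsilon,e_\nu(\tilde\theta)\bigr).
\end{gather*}
\end{lemma}

\begin{proof}
Choose $\rho\in(\sigma,r(\theta))$ and $b_0<b$ with $\mu_\theta(\rho)<b_0$. Choose $\rho'$ so close to $r(\theta)$ that $t'\le c_*\min(t,e_\nu(\theta))$. Choose $b_1>0$ with $\mu_\theta(\rho')<b_0+b_1$.

Take $\rho^-\in(\sigma,\rho)$ and replace $(\theta,\rho,\rho')$ by $(\theta_n,\rho^-,\rho_n')$ with $n$ large. By Proposition \ref{prop:perturb}, the new triple satisfies the same conditions, with $b_1$ replaced by $(1-\delta_*)b_1$. The change in $\theta$, the loss of $\area K_\theta$ and the new value of $t'$ are as small as we wish. Repeat until $b_0+b_1<b$, and let $\tilde\sigma$ be the last value of $\rho'$.
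\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $b=\eta/2$ and $\vartheta_0=\theta_*$. Choose $\sigma_0>0$ with $\mu_{\vartheta_0}(\sigma_0)<b$. Given $(\vartheta_j,\sigma_j)$, obtain $(\vartheta_{j+1},\sigma_{j+1})$ from Lemma \ref{lem:stage}, with $\nu=j$ and a small $\epsilon_j<2^{-j-2}\eta$. By the last inequality of the lemma, there are an index $i$ and a closed interval $I_{j+1}$ centered at $\vartheta_{j+1}$ such that
\begin{equation}\label{eq:open}
 u_i^j(\theta)>\Upsilon(\theta)-\log\sigma_{j+1}\quad\text{and}\quad r(\theta)<e^{\epsilon_j}\sigma_{j+1}
\end{equation}
for all irrational $\theta\in I_{j+1}$. We make the intervals nested, and so short that the first $j$ partial quotients are constant on $I_{j+1}$. Their common point $\theta=\lim\vartheta_j$ is irrational, has partial quotients at least $N$, and is within $\eta$ of $\theta_*$.

Let $\sigma_\infty=\lim\sigma_j$. Upper semicontinuity gives $r(\theta)\ge\sigma_\infty$, and \eqref{eq:open} gives equality. So $\theta$ is a Brjuno number. For each $j$,
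\[
 B(\theta)=\Upsilon(\theta)-\log\sigma_\infty<u_i^j(\theta)
\]
for the index $i$ in \eqref{eq:open}. By Yoccoz's criterion, $\theta$ is a Herman number.

The linearizing maps of $f_{\vartheta_j}$ converge to that of $f_\theta$ on $D(0,\sigma_\infty)$. For $\rho<\sigma_\infty$, Fatou's lemma gives $\mu_\theta(\rho)\le\liminf\mu_{\vartheta_j}(\rho)\le b$. The interior of $K_\theta$ is the union of the preimages of $\Delta_\theta$, so it has area at most $b$. On the other hand, $\limsup K_{\vartheta_j}\subset K_\theta$ gives $\area K_\theta>\area K_{\theta_*}-\eta/2$. Hence $\area J_\theta>\area K_{\theta_*}-\eta$.
\end{proof}

\appendix
\section{Separation of the critical orbit}

\begin{proposition}\label{prop:gap}
There is a universal $c>0$ such that, for every $k\ge1$, the points $\alpha,c_0,\dots,c_k$ of $f_\tau$ are distinct whenever $\im\tau>-c/k^2$.
\end{proposition}

\begin{proof}
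Suppose two of them coincide. Then $P=\{\alpha,c_1,\dots,c_k\}$ is forward invariant, $2\le|P|\le k+1$, and $\alpha$ is repelling. Put $h=-\im\tau>0$ and $X=\C\setminus P$. The map $f=f_\tau$ is a covering from $f^{-1}(X)\subsetneq X$ onto $X$. Let $\pi:\UHP\to X$ be the universal covering, normalized so that $z\mapsto z+1$ is the loop around $\alpha$.

By an \emph{arc} we mean an oriented geodesic of $X$ from the cusp $\alpha$ to itself. Its length, truncated at the horocycles $\im z=1$, is $2\log\gamma$, where $\gamma$ is the modulus of the lower left entry of a deck transformation. Each half of the arc lifts to a vertical ray starting at height $1/\gamma$. Let $\omega$ be the least value of $\gamma$. Shimizu's lemma gives $\omega\ge1$. The horoball $\{\im z>1/\omega\}/\Z$ embeds in $X$, so $\omega\le\area_{\rm hyp}X\le2\pi k$. Call an arc \emph{small} if $\gamma\le2\omega$. Since the translates of this horoball are disjoint, the initial rays of distinct small arcs have abscissas $\xi\in\R/\Z$ at least $1/(4\omega)$ apart. In particular there are finitely many small arcs.

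The branch of $f^{-1}$ fixing $\alpha$ lifts to $g:\UHP\to\UHP$ commuting with $z\mapsto z+1$. By the Herglotz formula,
\[
 g(z)=z+b-\int_{\R/\Z}\cot\pi(z-x)\,d\nu(x),
\]
where $b\in\R$ and $\nu$ is a positive measure of mass $h$. Suppose that $h\le\epsilon/\omega^2$ with $\epsilon$ small. For $\im z\ge1/(8\omega)$ we then have $|g'-1|\lesssim\epsilon$ and $|g(z)-z-b|\lesssim\epsilon\im z$. So $g^{-1}$ is defined for $\im z>1/(4\omega)$, where it is a lift of $f$. At $\xi+it$ it expands the hyperbolic metric by at most $1+C\int W(\xi-b-x,t)\,d\nu(x)$, where
\[
 W(u,t)=(\|u\|^2+t^2)^{-1}\ \text{ for }t\le1,\qquad W(u,t)=t^{-1}\ \text{ for }t>1 .
\]
Summing over the abscissas of all small arcs,
\[
 \sum_\xi\int_{1/(2\omega)}^\infty\int W(\xi-b-x,t)\,d\nu(x)\,\frac{dt}t\ \lesssim\ h\omega\int_{1/(2\omega)}^\infty\frac{dt}{t^2}\ \lesssim\ \epsilon .
\]

Thus $f$ maps each small arc to a proper curve in $X$, which we straighten to a new arc. The new arc is strictly longer, because the inclusion $f^{-1}(X)\to X$ is a strict contraction. The increases in length, summed over all small arcs, total $O(\epsilon)$. Start with an arc that has $\gamma=\omega$ and iterate. We obtain infinitely many distinct arcs, all of them small. This is a contradiction. Hence $h\gtrsim\omega^{-2}\gtrsim k^{-2}$.
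\end{proof}

\end{document}
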